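\documentclass[11pt,a4paper]{article}
\usepackage[margin=27mm]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\ad}{ad}
\renewcommand{\Re}{\operatorname{Re}}
\newcommand{\ii}{\mathrm i}
\newcommand{\one}{\mathbf 1}
\newcommand{\dG}{\mathrm d\Gamma}
\newcommand{\br}[1]{\langle #1\rangle}
\newcommand{\cA}{\mathcal A}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
\newcommand{\cR}{\mathcal R}
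\newcommand{\cW}{\mathcal W}
\newcommand{\fA}{\mathfrak A}
\newcommand{\sn}{\mathsf n}
\newcommand{\ba}{\mathbf a}
\newcommand{\bb}{\mathbf b}

\title{Polynomial and almost-linear light cones\\ for continuum Fermi and Bose gases}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove Lieb--Robinson bounds for non-relativistic fermions and bosons in the continuum. The pair potential is smooth, non-negative, of finite range and positive at the origin. There is no ultraviolet cutoff, and all bounds are uniform in the volume. For initial states with bounded local moments of momentum and particle number in dimension $d\le3$, we obtain the light cone $|x|\sim t^\gamma$ for every $\gamma>12/(10-3d)$. For Gibbs states we obtain every $\gamma>1$, in every dimension, and this range is sharp. The previous bound for this model, due to Lemm, Lu and Singh, concerns fermions in $d=1$ and has an exponential light cone.
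\end{abstract}

\section{Introduction and main results}

A Lieb--Robinson bound (LRB) \cite{LR} says that a time-evolved local observable stays inside a light cone, up to a small error. For spin systems such bounds underlie the construction of infinite-volume dynamics, the theory of gapped phases and many simulation algorithms; see \cite{CLY}. The standard proofs need bounded local terms. Three lines of work go beyond that case.
\begin{itemize}
\item[(i)] For Bose--Hubbard models there are polynomial light cones for states of bounded density \cite{KVS,EL}, and linear or almost-linear ones for suitable stationary states \cite{KS,YL}. Lattice $\phi^4$ models were treated recently in \cite{LS,SKK}.
\item[(ii)] For continuum fermions with a smeared interaction there are LRBs in operator norm \cite{GNRS,HLS}. Without smearing, the dynamics in general does not even preserve the CAR algebra \cite{Si}.
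\item[(iii)] Lemm, Lu and Singh \cite{LLS} proved the first LRB for the unregularized Hamiltonian
\begin{equation}\label{eq:H}
H_N=\sum_{i=1}^N(-\Delta_{x_i})+\sum_{i<j}W(x_i-x_j).
\end{equation}
For fermions in $d=1$ and states with bounded local moments, they bound the commutator by $C_ke^{c_k|t|}\br{x-y}^{-k}$. Their proof uses a one-dimensional form of the Pauli principle, and they leave higher dimensions and bosons open.
\end{itemize}
We improve on (iii) in three ways.
\begin{itemize}
\item[(a)] The exponential light cone becomes polynomial.
\item[(b)] The bound holds for $d=1,2,3$, and for bosons as well as fermions.
\item[(c)] In thermal equilibrium the light cone is almost linear, in every dimension.
\end{itemize}

\subsection{Setup}
Let $W\in C_c^\infty(\mathbb R^d)$ be even and non-negative, with support in $\{|x|_\infty<r_0\}$. We periodize it on $\Lambda=\mathbb R^d/L\mathbb Z^d$, where $L\ge16(r_0+3)$ is an integer. On $\Lambda$, $|x-y|$ is the periodic sup-distance and $B_R(x)$ is the corresponding open ball. Points of $\mathbb Z^d/L\mathbb Z^d$ are called \emph{sites}. We write $\br t=(1+|t|^2)^{1/2}$ and $p=-\ii\nabla$.

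Let $\cF$ be the fermionic or the bosonic Fock space over $L^2(\Lambda)$. The Hamiltonian $H=K+V$, with $K=\dG(p^2)$, acts on the $N$-particle sector as \eqref{eq:H}. We put $\tau_t(A)=e^{\ii tH}Ae^{-\ii tH}$. The number of particles in $X$ is $\cN_X$, and $\cN=\cN_\Lambda$.

Let $\mathfrak P(x)$ be the set of polynomials of definite parity in the operators $a(f),a^*(f)$ with $f\in C_c^\infty(B_1(x))$. The graded commutator $[A,B]_{\rm gr}$ is the anticommutator if $A$ and $B$ are odd fermionic polynomials, and the commutator otherwise.

\subsection{Local moments}
Fix a smooth $\chi\ge0$ supported in $B_{7/8}(0)$ whose translates $\chi_z$ by sites satisfy $\sum_z\chi_z^2=1$.

\begin{definition}
For $s\in\mathbb N_0$ let $\cA_{s,z}=\dG(\chi_z\br p^{2s}\chi_z)$ and $n_z=\cN_{B_1(z)}$. The $s$-th local moment of a state $\rho$ is
\[
M_s(\rho)=\max_z\Tr\rho\bigl(\cA_{s,z}+(1+n_z)^s\bigr).
\]
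\end{definition}

For fermions in $d=1$ and even $s$, \cite[Lemma 5.1]{LLS} gives $\cA_{s,z}\le C(\cE_z^s+\cN_{B_{2+r_0}(z)}^s)$, where $\cE_z$ is the local energy of that paper. So $M_s$ is at most a constant times the $s$-th moment used there, and all states admitted there are admitted here.

\subsection{Main results}

\begin{theorem}[General states]\label{thm:main}
Let $d\le3$, $W(0)>0$ and
\[
\gamma>\gamma_d:=\frac{12}{10-3d},\qquad\text{that is,}\quad\gamma_1=\tfrac{12}7,\quad\gamma_2=3,\quad\gamma_3=12.
\]
For $k\in\mathbb N$, $A\in\mathfrak P(x)$ and $B\in\mathfrak P(y)$ there are $s$ and $C$ such that every state with $M_s(\rho)<\infty$ satisfies
\begin{equation}\label{eq:main}
\|[\tau_t(A),B]_{\rm gr}\,\rho^{1/2}\|_2\le C\,M_s(\rho)^{1/2}\,|x-y|^{-k}
\qquad\text{whenever }|x-y|\ge\br t^\gamma.
\end{equation}
For $d=1$ and $\gamma>2$ the assumption $W(0)>0$ can be dropped.
\end{theorem}

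\begin{theorem}[Gibbs states]\label{thm:gibbs}
Let $d\ge1$, $W(0)>0$, $\gamma>1$, $\mu\in\mathbb R$ and $\beta_0>0$. For $k\in\mathbb N$, $A\in\mathfrak P(x)$ and $B\in\mathfrak P(y)$ there is $C$ such that, for all $\beta\ge\beta_0$, the state $\rho=e^{-\beta(H-\mu\cN)}/\Tr e^{-\beta(H-\mu\cN)}$ satisfies
\begin{equation}\label{eq:gibbs}
\|[\tau_t(A),B]_{\rm gr}\,\rho^{1/2}\|_2\le C\,|x-y|^{-k}
\qquad\text{whenever }|x-y|\ge\br t^\gamma.
\end{equation}
\end{theorem}

Here $\|\cdot\|_2$ is the Hilbert--Schmidt norm. The constants are independent of $L,t,x,y$ and $\rho$. They depend on $A$ and $B$ only through their degrees, their coefficients and finitely many Sobolev norms of their test functions.

For fermions $A$ and $B$ are bounded, so \eqref{eq:main} gives the bound $CM_s(\rho)^{1/2}\br t^{\gamma k}\br{x-y}^{-k}$ for all $t$. Thus $\br t^{\gamma k}$ replaces $e^{c_k|t|}$ in \cite[Theorems 1.4 and 1.5]{LLS}, for every potential considered there. The price is a moment order $s$ that is larger than their $2k+6$.

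\begin{remark}[Sharpness and what remains open]
Theorem \ref{thm:gibbs} is false for $\gamma=1$. Take $\mu<0$ and $\beta\to\infty$, so that $\rho$ tends to the vacuum. For $A=a(f)$ and $B=a^*(g)$ the left side of \eqref{eq:gibbs} tends to $|\br{f,e^{\ii t\Delta}g}|$. As $L\to\infty$, this is of order $t^{-d/2}$ along suitable rays $x-y=2t\xi$ with $|\xi|_\infty\ge1$.

For general states we do not reach the almost-linear cone, we do not claim that $\gamma_d$ is optimal, and we prove no bound for $d\ge4$.
\end{remark}

\subsection{Proof strategy}
As in \cite{LLS}, we compare the dynamics with a truncated one and place the truncation errors on the exact evolution. The control of these errors is different, and it does not use the Pauli principle.

\emph{Locality at speed $v$.} If momenta stay below $v$ and local particle numbers below $v^2$, we show that information moves with speed at most $v^{1+\delta}$. The truncated local terms have norm $v^4$, so the standard LRB would lose too much. However, each commutator with the Hamiltonian costs only a factor $v$. Velocity bounds in terms of commutators appear in \cite{PHKM,HHKL}, and we concatenate short-time approximations as in \cite{KS}.

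\emph{Finite clouds.} In a cloud of total energy $\lambda$, energy conservation allows momenta up to $\lambda^{1/2}$. We show that, roughly, only momenta up to $T^{1/5}\lambda^{3/10}$ can be created within time $T$. The proof combines a modified energy, in the spirit of \cite{PTV}, with an interaction Morawetz inequality \cite{CKSTT,PV}. The Morawetz functional used here pairs a high moment of one particle with the \emph{energy} of all the others.

\emph{Bootstrap.} By locality, a particle of momentum $Q$ at time $T$ is produced by the cloud within distance about $TQ$. This cloud has energy about $(TQ)^d$. For $d\le3$ it cannot produce the particle once $Q\gg T^{\gamma_d-1}$. The reduction to finite clouds is modelled on the partial dynamics of classical infinite systems \cite{La,FD,CMP}. The fact that a fast particle leaves a dense region quickly is also the mechanism in \cite{CMP}.

\emph{Gibbs states.} Here a form of the energy--entropy balance inequality \cite[Section 5.3]{BR} bounds the local moments uniformly in time, also after local perturbations.

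\begin{remark}[Where $d\le3$ is used]
The bootstrap closes exactly when $3d/10<1$. A clump that stores the whole energy $\lambda$ can release momenta $\lambda^{1/4}$. So for $d\ge4$ an argument of this type would need more information than the energy of the cloud.
\end{remark}

\subsection{Organization of the paper}
Section \ref{sec:key} states three key propositions and deduces both theorems. Section \ref{sec:approx} proves the local approximation. Section \ref{sec:cloud} treats finite clouds, and Section \ref{sec:boot} carries out the bootstrap. Section \ref{sec:gibbs} treats Gibbs states. Appendix \ref{app} contains an elliptic estimate.

\section{Key estimates and proof of the main results}\label{sec:key}

\subsection{Conventions}
Constants in $\lesssim$ and $\approx$ may depend on $d,W,\chi,A,B$ and on fixed parameters such as moment orders. They do not depend on $L$, the particle number, the state, or the large parameters $T,v,\cE,P,Q,\omega$. The letter $c$ denotes an exponent that may change from line to line but \emph{never depends on a moment order}.

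We work with vectors $\psi\in\cF\otimes\mathfrak K$, where $\mathfrak K$ is a passive Hilbert space. This includes $\psi=\rho^{1/2}$. We write $\psi_t=e^{-\ii tH}\psi$ and
\[
m_s(\psi)^2=\max_z\br{\psi,(\cA_{s,z}+(1+n_z)^s)\psi}.
\]
By the partition of unity, $m_s$ also controls the same expression with any other smooth cutoff and any other ball of bounded size. Put
\[
\cW=1+\cN+V,\qquad\hat H=K+\cW,\qquad\mathscr D=\textstyle\bigcap_kD(\hat H^k).
\]
By Lemmas \ref{lem:ell} and \ref{lem:ins} below, $\mathscr D$ is invariant under polynomials and all $m_s$ are finite on it. For $A\in\mathfrak P(x)$ define
\begin{align*}
m_{s,T}(\psi)&=\sup_{|t|\le T}m_s(\psi_t),\\
m^A_{s,T}(\psi)&=\sup\bigl\{m_s(e^{-\ii t_2H}A'e^{-\ii t_1H}\psi):\ |t_1|,|t_2|\le T,\ A'\in\{1,A\}\bigr\}.
\end{align*}

Let $X[R]$ be the $R$-neighborhood of $X\subset\Lambda$. Let $\fA_X$ be the algebra of bounded operators on the first factor of $\cF=\cF(L^2(X))\otimes\cF(L^2(X^c))$. Even elements of $\fA_X$ commute with $\fA_Y$ if $X\cap Y=\varnothing$. For $A\in\mathfrak P(x)$ and $v\ge1$ we set $A^\le=A\one(\cN_{B_1(x)}\le v^2)\in\fA_{B_1(x)}$ and $A^>=A-A^\le$. The usual number bounds give, for large $s$,
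\begin{equation}\label{eq:trunc}
\|A^\le\|\lesssim v^c,\qquad\|A^>\psi\|\lesssim v^{c-s}m_s(\psi).
\end{equation}

\subsection{Key propositions}

\begin{proposition}[Local approximation]\label{prop:approx}
Let $0<\delta<1$ and $s_1\ge4$. There is $C$ such that the following holds for $T\ge1$, $v\ge C$ and $R=CTv^{1+\delta}$. Let $|t|\le T$, and let $X$ be a union of at most two balls of radius at most $R+1$. There is an even unitary $u\in\fA_{X[R]}$ such that $\tilde\tau_t(O)=u^*Ou$ satisfies
\begin{align}
|\br{\phi,(\tau_t(O)-\tilde\tau_t(O))\psi}|&\lesssim TR^dv^{4-s}\|O\|\bigl(m_{s,T}(\phi)\|\psi\|+\|\phi\|m_{s,T}(\psi)\bigr),\label{eq:weak}\\
\bigl|\|O\psi_t\|-\|\tilde\tau_t(O)\psi\|\bigr|&\lesssim TR^dv^{4-s}\|O\|\,m_{s,T}(\psi)\label{eq:strong}
\end{align}
for all $O\in\fA_X$, $\phi,\psi\in\mathscr D$ and $4\le s\le s_1$.
\end{proposition}

\begin{proposition}[Propagation of moments]\label{prop:mom}
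Assume either $d\le3$, $W(0)>0$ and $\alpha>\gamma_d-1$, or $d=1$ and $\alpha>1$. For every large odd $s$ there is $s'$ such that
\[
m^A_{s,T}(\psi)\lesssim T^{\alpha s+c}\,m_{s'}(\psi)\qquad(T\ge1,\ \psi\in\mathscr D).
\]
\end{proposition}

\begin{proposition}[Moments near equilibrium]\label{prop:gibbs}
In the setting of Theorem \ref{thm:gibbs}, $\rho^{1/2}\in\mathscr D$ and $m^A_{s,T}(\rho^{1/2})+m^A_{s,T}(B\rho^{1/2})\lesssim1$ for every $s$, uniformly in $T$.
\end{proposition}

\subsection{Proof of the main results from the key propositions}

\begin{proof}[Proof of Theorems \ref{thm:main} and \ref{thm:gibbs}]
Let $\psi=\rho^{1/2}$. We may assume $\psi\in\mathscr D$. Indeed, at fixed $L$ the norm $m_s$ is equivalent to the form norm of $\dG(\br p^{2s})+(1+\cN)^s$. So $\mathscr D$ is dense in it, and both sides of \eqref{eq:main} are continuous for large $s$.

There is $\alpha\in[0,\gamma-1)$ such that, for every large odd $s$,
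\begin{equation}\label{eq:hyp}
m^A_{s,T}(\psi)+m^A_{s,T}(B\psi)\lesssim T^{\alpha s+c}\,\mathsf M\qquad(T\ge1).
\end{equation}
For Gibbs states this holds with $\alpha=0$ and $\mathsf M=1$. For Theorem \ref{thm:main} it holds with $\mathsf M=m_{s''}(\psi)$ for some $s''$, because Proposition \ref{prop:mom} for $B$ and $T=1$ also bounds $m_{s'}(B\psi)$.

Let $\mathsf d=|x-y|$ and $T=\br t\le\mathsf d^{1/\gamma}$. If $\mathsf d$ is bounded, then so is $T$, and \eqref{eq:hyp} suffices. For large $\mathsf d$ choose $\vartheta>\alpha/\gamma$ and $\delta>0$ with $1/\gamma+(1+\delta)\vartheta<1$. Put $v=\mathsf d^\vartheta$ and apply Proposition \ref{prop:approx} with $X=B_1(x)$ and $s_1=s$. Then $R<\mathsf d-2$, so $\tilde A=\tilde\tau_t(A^\le)$ satisfies $[\tilde A,B^\le]_{\rm gr}=0$.

Let $\phi=\tau_t(A)\psi$. Since $\tau_t$ and $\tilde\tau_t$ are homomorphisms,
\[
\|\phi-\tilde A\psi\|^2=\|A^>\psi_t\|^2+\br{\psi,(\tilde\tau_t-\tau_t)(A^{\le*}A^\le)\psi}-2\Re\br{\phi,(\tilde\tau_t-\tau_t)(A^\le)\psi}.
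\]
We have $m_{s,T}(\phi)\le m^A_{s,2T}(\psi)$. Also $\|\phi\|+\|\psi\|\lesssim T^c\mathsf M$, by \eqref{eq:hyp} at a fixed order. Hence \eqref{eq:trunc}, \eqref{eq:weak} and \eqref{eq:hyp} give
\[
\|(\tau_t(A)-\tilde A)\psi\|\lesssim\mathsf d^c(T^\alpha/v)^{s/2}\mathsf M.
\]
The same holds with $B\psi$ in place of $\psi$. With the sign of the graded commutator,
\[
[\tau_t(A),B]_{\rm gr}\psi=(\tau_t(A)-\tilde A)B\psi+\tilde AB^>\psi\mp B^>\phi\mp B^\le(\tau_t(A)-\tilde A)\psi.
\]
By the last estimate, \eqref{eq:trunc} and \eqref{eq:hyp}, each term is $\lesssim\mathsf d^{\,c-(\vartheta-\alpha/\gamma)s/2}\mathsf M$. Take $s$ large.
\end{proof}

\section{Approximation by local observables}\label{sec:approx}

\subsection{Truncation of the local terms}
Write $H=\sum_zh_z$, where
\[
h_z=\frac12\sum_i\{\chi_z^2(x_i),p_i^2\}+\frac12\sum_{i\ne j}\chi_z^2(x_i)W(x_i-x_j).
\]
Let $\ell=\lceil s_1/\delta\rceil$ and $v\ge\ell(\ell+1)$. Truncating the power series of $\xi^2$ in the variable $\sin^2(\xi/2)$ gives a real even trigonometric polynomial $\varpi$ of degree $\ell$ with $|\varpi(\xi)-\xi^2|\lesssim|\xi|^s$ on $\mathbb R$ for $2\le s\le\ell$. Put $\varpi_v(p)=v^2\sum_{a=1}^d\varpi(p^{(a)}/v)$. This is a combination of translations by at most $\ell/v$, and
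\begin{equation}\label{eq:fd}
|\varpi_v(p)-p^2|\lesssim v^{2-s}|p|^s.
\end{equation}
Let $\tilde h_z$ be $h_z$ with $p^2$ replaced by $\varpi_v(p)$.

Put $r=r_0+5$. Take $\zeta\in C_c^\infty(B_r(0);[0,1])$ equal to $1$ on $B_{r-1}(0)$, and let $\nu_z=\dG(\zeta(\cdot-z))$. Let $\theta:[0,\infty)\to[0,1]$ be smooth, equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. Define
\[
h_z^v=\theta(\nu_z/v^2)\,\tilde h_z,\qquad H_Z=\sum_{z\in Z}h_z^v.
\]
The two factors of $h_z^v$ commute, because $\tilde h_z$ moves particles only within $B_2(z)$. So $h_z^v$ is self-adjoint and even. It is bounded by Lemma \ref{lem:nest}, and it lies in $\fA_{B_r(z)}$.

\begin{lemma}[Truncation error]\label{lem:err}
For $4\le s\le s_1$ we have $\|(h_z-h_z^v)\psi\|\lesssim v^{4-s}m_s(\psi)$.
\end{lemma}

\begin{proof}
Write $h_z-h_z^v=\theta\,(h_z-\tilde h_z)+(1-\theta)h_z$. On the support of $\theta$, at most $2v^2$ particles contribute to $h_z-\tilde h_z$. By Cauchy--Schwarz and \eqref{eq:fd}, the first term is $\lesssim v^{3-s}m_s(\psi)$.

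Let $n=\cN_{B_r(z)}$, and let $k_i$ be one plus the number of particles other than $i$ in $B_r(z)$. Note that $k_i$ commutes with $x_i$ and $p_i$. Cauchy--Schwarz gives
\[
\|(1-\theta)h_z\psi\|^2\lesssim\|\one(n>v^2)n^2\psi\|^2+\sum_i\|\one(k_i>v^2)k_i^{1/2}\br{p_i}^2\zeta(x_i-z)\psi\|^2.
\]
Now use $\one(k>v^2)\,k\br\xi^4\le v^{8-2s}(\br\xi^{2s}+k^{s-1})$.
\end{proof}

\subsection{Nested commutators}

\begin{lemma}\label{lem:nest}
For every set $Z$ of sites and $0\le k\le\ell$ we have $\|\ad_{H_Z}^k(h_z^v)\|\lesssim v^{k+4}$.
\end{lemma}

\begin{proof}
Only the boundedly many sites within distance $2\ell r$ of $z$ contribute, and we discard the others. On the $N$-particle sector, $h_{z'}^v=\sum_\ba G_{z',\ba}S_\ba$. Here $S_\ba u(x)=u(x+\ba)$ and $G_{z',\ba}$ is a function. The shift $\ba$ is zero or moves one coordinate of one particle by at most $\ell/v$. The nested commutator has the form $\sum_\bb F_\bb S_\bb$ and is symmetric or antisymmetric. By the Schur test it suffices to bound $\sum_\bb|F_\bb(x)|$ at each configuration $x$.

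\emph{Step 1: Few particles can move.} Fix $x$. Consider the retained sites $z'$ for which $B_3(z')$ contains at most $2v^2$ particles of $x$, and let $J$ be the set of all particles in these balls. Then $|J|\lesssim v^2$. To compute $F_\bb(x)$, one evaluates the $G_{z',\ba}$ only at configurations $y$ with $\sum_j|y_j-x_j|\le1$. If $G_{z',\ba}(y)\ne0$ and $\ba$ moves particle $j$, then $y_j\in B_2(z')$ and $\nu_{z'}(y)\le2v^2$. This forces $j\in J$. So we may delete all terms that move a particle outside $J$.

\emph{Step 2: Each commutator costs a factor $v$.} Let $|F|_m$ be the sum of the sup norms of all derivatives of $F$ of order at most $m$ in the coordinates of $J$. This norm is translation invariant, and $|FG|_m\lesssim|F|_m|G|_m$.

A derivative of $\theta(\nu_{z'}/v^2)$ that involves $l$ different particles is $O(v^{-2l})$. On the support of this function, at most $2v^2$ particles enter $\tilde h_{z'}$. Hence a derivative of $G_{z',0}$ that involves $l$ particles is $O(v^{4-2l})$. For $\ba\ne0$, a derivative of $G_{z',\ba}$ that involves $l$ particles besides the moved one is $O(v^{2-2l})$. Since $|J|\lesssim v^2$, the coefficients $G_\ba$ of $H_Z$, and those of $h_z^v$, satisfy
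\[
|G_\ba|_m\lesssim v^2\quad(\ba\ne0),\qquad\sum_\ba|\partial G_\ba|_m\lesssim v^2,\qquad\sum_\ba|G_\ba|_m\lesssim v^4,
\]
where $\partial$ is any single coordinate derivative in $J$. Now
\[
[H_Z,FS_\bb]=\sum_\ba\Bigl(G_\ba\bigl(F(\cdot+\ba)-F\bigr)-F\bigl(G_\ba(\cdot+\bb)-G_\ba\bigr)\Bigr)S_{\ba+\bb}.
\]
All shifts have $\ell^1$-norm $O(1/v)$, and each coordinate is moved by boundedly many $\ba$. So the $|\cdot|_m$-norms of the coefficients on the right sum to $\lesssim v|F|_{m+1}$. Iterate $k$ times, starting from $h_z^v$.
\end{proof}

\subsection{Proof of Proposition \ref{prop:approx}}
Divide the time interval from $0$ to $t$ into at most $2Tv^{1+\delta}$ steps of length at most $v^{-1-\delta}$. We define $O(t')$ step by step, starting from $O(0)=O$ and the region $X$. If the current region is $X'$, let $Z$ be the set of sites within distance $(2\ell+1)r$ of $X'$. Evolve by $H_Z$ during the step, and then replace $X'$ by $X'[(2\ell+2)r]$. This defines $\tilde\tau_t(O)=O(t)$, with $u\in\fA_{X[R]}$.

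If $z\notin Z$ and $k<\ell$, then $\ad_{H_Z}^k(h_z^v)$ commutes with $\fA_{X'}$. Taylor's formula and Lemma \ref{lem:nest} therefore give, throughout the step,
\begin{equation}\label{eq:short}
\|[h_z^v,O(t')]\|\lesssim v^{-(1+\delta)\ell}v^{\ell+4}\|O\|\le v^{4-s_1}\|O\|\qquad(z\notin Z).
\end{equation}
In the sense of forms,
\[
\frac{\mathrm d}{\mathrm dt'}\br{\phi_{t-t'},O(t')\psi_{t-t'}}=-\ii\br{\phi_{t-t'},[H-H_Z,O(t')]\psi_{t-t'}}.
\]
If $B_r(z)$ misses the region of $O(t')$, then $h_z$ is a symmetric differential operator in the other tensor factor, and its contribution vanishes. This leaves $O(R^d)$ sites. Each contributes a commutator with $h_z-h_z^v$, and those outside $Z$ also contribute a commutator with $h_z^v$. Lemma \ref{lem:err} and \eqref{eq:short} give \eqref{eq:weak}.

For \eqref{eq:strong}, apply the same identity to $O^*O$ with $\phi=\psi$. For $h=h_z^v$ we have $|\br{\psi,[h,O^*O]\psi}|\le2\|O\psi\|\,\|[h,O]\psi\|$. So $y(t')=\|O(t')\psi_{t-t'}\|^2$ satisfies $|y'|\lesssim y^{1/2}R^dv^{4-s}\|O\|m_{s,T}(\psi)$. Integrate. \qed

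\section{Momentum growth in a finite cloud}\label{sec:cloud}

On $\Lambda^N$ let $D^b$ be the tensor of all $b$-th derivatives, and $\nabla_i^b$ that of the derivatives in $x_i$. Tensors carry the Euclidean norm. Put
\[
[u]_k=\sum_{b=0}^k\|\cW^{(k-b)/2}D^bu\|.
\]
The following lemma is proved in Appendix \ref{app}. It needs no permutation symmetry.

\begin{lemma}\label{lem:ell}
Uniformly in $N$ and $L$, $\ \|\hat H^{k/2}u\|\approx[u]_k\approx\|K^{k/2}u\|+\|\cW^{k/2}u\|$.
\end{lemma}

Fix $0<\delta<1$ and an odd $s\ge3$. For $\cE,T,P\ge1$ set
\begin{gather*}
\lambda=\cE^{1+\delta},\qquad\Theta=1+\frac{\lambda^2}{P^4}+\frac\lambda{PT}+\frac\lambda L,\\
\|\psi\|_{(k)}=\|(1+\hat H/\cE)^k\psi\|,\qquad G_s(\psi)=\br{\psi,\dG(|p|^{2s})\psi}.
\end{gather*}
We call $P$ \emph{admissible} if $P\ge\lambda^{1/2}$, or if $W(0)>0$ and
\begin{equation}\label{eq:adm}
\lambda^{1/2}P^{-2}+TP^{-2}\Theta^{3/4}\le\varepsilon.
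\end{equation}

\begin{proposition}\label{prop:cloud}
If $\varepsilon$ is small and $k$ is large, depending on $s$ and $\delta$, then every admissible $P$ satisfies
\[
G_s(\psi_t)\lesssim G_s(\psi)+\lambda^2P^{2s}\|\psi\|_{(k)}^2\qquad(|t|\le T,\ \psi\in\mathscr D).
\]
\end{proposition}

\subsection{Preliminaries}
It suffices to treat a scalar-valued $N$-particle function with $\|\psi\|_{(k)}=1$. If $P\ge\lambda^{1/2}$ or $N>\lambda$, the claim follows from $\dG(|p|^{2s})\le K^s\lesssim\hat H^s$. In the second case we use that $\hat H\le(\hat H/\cE)^{1+1/\delta}$ on the spectral subspace $\hat H>\lambda$. So assume $N\le\lambda$, $W(0)>0$ and \eqref{eq:adm}. We write $\psi$ for $\psi_t$.

\paragraph{Weights.} Let $\kappa$ be the $L$-periodization of $e^{-\br y}$ on $\mathbb R$, and $w$ that of $e^{-2d\br x}$ on $\mathbb R^d$. All derivatives of either function are bounded by multiples of the function itself. Let $\varphi$ be the odd periodic function with $\varphi'=\kappa-\bar\kappa$, where $\bar\kappa\approx1/L$ is the mean of $\kappa$. It is uniformly bounded.

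Let $e$ range over $\{-1,0,1\}^d\setminus\{0\}$. For a function $f$ on the circle write $f_{ij}=f(e\cdot(x_i-x_j))$. Define
\[
U_i=\sum_{j\ne i}W(x_i-x_j),\qquad\sn_i=\sum_{j=1}^Nw(x_i-x_j),\qquad V_i[f]=\frac12\sum_{j,l\ne i}f_{ij}W(x_j-x_l).
\]
The last sum includes $j=l$. We have $\sn_i\gtrsim1$ and $|D^bU_i|+|D^b\sn_i|\lesssim\sn_i$. Moreover,
\begin{equation}\label{eq:ss}
\sn_i^2+\sum_j\sn_j\lesssim\cW,\qquad\sn_i^2+\sum_{j\ne i}\kappa_{ij}\sn_j\lesssim1+V_i[\kappa].
\end{equation}
To see this, tile $\Lambda$ by cubes so small that $W(x-y)\ge W(0)/2$ for $x,y$ in one cube. The right sides dominate the sum of the squared occupation numbers of the cubes, weighted by $\kappa$ in the second case. Cauchy--Schwarz bounds the left sides by the same sums, since $w(x)$ decays faster than $\kappa(e\cdot x)$ varies.

\paragraph{Energy cutoff.} By Lemma \ref{lem:ell}, $[\psi]_m\lesssim\cE^{m/2}$ for $m\le2k$. Since $\lambda=\cE^{1+\delta}$, Markov's inequality gives, for large $k$,
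\[
\|\one(\cW>\lambda)\cW^2D^b\psi\|+\|\one(K>\lambda)D(\sn_i^a\nabla_i^b\psi)\|\lesssim\lambda^{-10}\qquad(b\le s+1,\ a\in\{0,1\}).
\]
So below we may replace $\cW$ and $K$ by $\lambda$. As $N\le\lambda$, the errors sum to $O(1)$. They are absorbed by the constant term in $\cG$, defined next.

\paragraph{Functionals.} Put $u_i=|p_i|^{s-1}\psi$; this is a derivative of $\psi$ because $s$ is odd. The modified energy is
\[
\cG=\lambda^2P^{2s}+\sum_i\bigl(\|p_iu_i\|^2+s\br{u_i,U_iu_i}\bigr).
\]
Since $0\le U_i\lesssim\cW^{1/2}$ and $\lambda^{1/2}\le P^2$, we have $\cG\approx G_s(\psi)+\lambda^2P^{2s}$. For each $e$ let
\begin{gather*}
q_i=e\cdot p_i,\qquad g_i=q_i^{s-2}p_i\psi,\qquad\phi_{ij}=p_i\otimes p_j\psi,\\
\sigma_{ij}=(q_i-q_j)(q_i^{2s-3}-q_j^{2s-3})\approx(q_i-q_j)^2(q_i^2+q_j^2)^{s-2},
\end{gather*}
and define
\[
\mathcal I_e=\sum_{i<j}\|\sigma_{ij}^{1/2}\kappa_{ij}^{1/2}\phi_{ij}\|^2,\qquad\mathcal J_e=\sum_i\int V_i[\kappa]\,|q_ig_i|^2,\qquad\cD=\cG+\sum_e(\mathcal I_e+\mathcal J_e).
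\]

\begin{lemma}
For $0\le b\le s$,
\begin{align}
\sum_i\bigl(\|\nabla_i^b\psi\|^2+\lambda^{-1}[\nabla_i^b\psi]_1^2\bigr)&\lesssim P^{2b-2s}\cG,\label{eq:b0}\\
\sum_i\bigl(\|\sn_i\nabla_i^b\psi\|^2+\lambda^{-1}[\sn_i\nabla_i^b\psi]_1^2\bigr)&\lesssim P^{2b-2s}\cD.\label{eq:b1}
\end{align}
\end{lemma}

\begin{proof}
The energy cutoff reduces the second summands to the first ones. Then \eqref{eq:b0} follows from $\br p^{2b}\lesssim P^{2b-2s}|p|^{2s}+P^{2b}$. By the Leibniz rule, $X_b=\sum_i\|\br{p_i}^b\sn_i\psi\|^2$ is equivalent to $\sum_i\sum_{b'\le b}\|\sn_i\nabla_i^{b'}\psi\|^2$. By \eqref{eq:ss}, $X_0\lesssim\lambda^2$ and
\[
X_s\lesssim\sum_{e,i}\|\sn_iq_ig_i\|^2+X_{s-1}\lesssim\cD+X_{s-1}.
\]
Interpolation gives $X_s\lesssim\cD$, and then $X_b\lesssim P^{2b-2s}X_s+P^{2b}X_0\lesssim P^{2b-2s}\cD$.
\end{proof}

\subsection{The modified energy}

\begin{lemma}\label{lem:energy}
$|\dot\cG|\lesssim P^{-2}\cG^{1/4}\cD^{3/4}+P^{-3}\cD$.
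\end{lemma}

\begin{proof}
With $W_{ij}=W(x_i-x_j)$, differentiation gives
\begin{gather*}
\dot\cG=\sum_{i<j}\br{\psi,R_{ij}\psi}+2s\sum_i\operatorname{Im}\br{U_iu_i,[|p_i|^{s-1},U_i]\psi},\\
R_{ij}=\ii[W_{ij},|p_i|^{2s}+|p_j|^{2s}]+s\sum_{l\in\{i,j\}}|p_l|^{s-1}\,\ii[p_i^2+p_j^2,W_{ij}]\,|p_l|^{s-1}.
\end{gather*}
The commutator in the last sum of the first line has order $s-2$ and coefficients $O(\sn_i)$. By \eqref{eq:b1} that sum is $\lesssim P^{-3}\cD$.

The differential operator $R_{ij}$ has coefficients supported where $x_i-x_j\in\supp W$. Up to terms of order $2s-2$ it equals $2s\nabla W(x_i-x_j)\cdot\mathsf s$, where
\[
\mathsf s=|p_j|^{2s-2}p_i-|p_i|^{2s-2}p_j,\qquad|\mathsf s|\lesssim|p_i|\,|p_j|\,|p_i-p_j|\,(|p_i|+|p_j|)^{2s-4}.
\]
A nonzero quadratic polynomial cannot vanish on $\{-1,0,1\}^d$. By compactness, $|\xi||\eta|^{s-2}\lesssim\sum_e|e\cdot\xi||e\cdot\eta|^{s-2}$ for $\xi,\eta\in\mathbb R^d$. With $\Omega=(1+p_i^2+p_j^2)^{1/2}$ we obtain
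\begin{equation}\label{eq:sym}
\Omega^{2-s}|\mathsf s|\lesssim|p_i|\,|p_j|\sum_e\sum_{l\in\{i,j\}}|(q_i-q_j)q_l^{s-2}|.
\end{equation}
Let $\eta_1,\eta_2$ be smooth functions of $x_i-x_j$ supported in $B_{r_0+2}(0)$, with $\eta_1=1$ near $\supp W$ and $\eta_2=1$ near $\supp\eta_1$. Put $Y_b=\|\Omega^b\eta_2\psi\|$. Then
\[
|\br{\psi,R_{ij}\psi}|\lesssim Y_{s-2}\|\Omega^{2-s}\mathsf s\,\eta_1\psi\|+Y_{s-1}^2.
\]
For $S=(q_i-q_j)q_l^{s-2}$, the vectors $S\,p_i\otimes p_j\,\eta_1\psi$ and $\eta_1\kappa_{ij}^{-1/2}S\kappa_{ij}^{1/2}\phi_{ij}$ differ by $O(Y_s)$ in norm. Also $S^2\lesssim\sigma_{ij}$, and $\eta_1\kappa_{ij}^{-1/2}$ is bounded. So \eqref{eq:sym} and Plancherel's theorem give
\[
\|\Omega^{2-s}\mathsf s\,\eta_1\psi\|\lesssim\sum_e\|\sigma_{ij}^{1/2}\kappa_{ij}^{1/2}\phi_{ij}\|+Y_s.
\]
Finally, $\Omega\le\br{p_i}+\br{p_j}$, so \eqref{eq:b0} and \eqref{eq:b1} give
\[
\sum_{i<j}Y_b^2\lesssim\sum_i\sum_{b'\le b}\|\sn_i^{1/2}\nabla_i^{b'}\psi\|^2\lesssim P^{2b-2s}(\cG\cD)^{1/2}.
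\]
Sum over $i<j$ by Cauchy--Schwarz and use $\cG\le\cD$.
\end{proof}

\subsection{The Morawetz estimate}

\begin{lemma}\label{lem:mor}
With $\cG^*=\sup_{|t|\le T}\cG$ we have $\int_{-T}^T\cD\,\mathrm dt\lesssim T\Theta\,\cG^*$.
\end{lemma}

\begin{proof}
Fix $e$ and define
\[
E_i=\sum_{j\ne i}p_j\cdot\varphi_{ij}p_j+V_i[\varphi],\qquad\mathcal M=\sum_i\Re\br{q_ig_i,E_ig_i}.
\]
Since $|\br{f,E_ig}|\lesssim[f]_1[g]_1$, \eqref{eq:b0} gives $|\mathcal M|\lesssim\lambda P^{-1}\cG$. We claim that
\begin{equation}\label{eq:claim}
\dot{\mathcal M}\ge\mathcal I_e+\mathcal J_e-C\cR,\qquad\cR:=\lambda P^{-2}(\cG\cD)^{1/2}+(1+\lambda/L)\cG.
\end{equation}
The lemma follows by summing over $e$ and integrating, since Young's inequality gives $\lambda P^{-2}(\cG\cD)^{1/2}\le\epsilon\cD+C_\epsilon\lambda^2P^{-4}\cG$.

\emph{Step 1: The energy flux.} The vectors $g_i$ and $q_ig_i$ solve the Schr\"odinger equation with the sources $f_i=[q_i^{s-2}p_i,U_i]\psi$ and $\tilde f_i=[q_i^{s-1}p_i,U_i]\psi$. By \eqref{eq:b0} and \eqref{eq:b1}, the sources contribute at most
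\[
C\sum_i\bigl([\tilde f_i]_1[g_i]_1+[q_ig_i]_1[f_i]_1\bigr)\lesssim\lambda P^{-2}(\cG\cD)^{1/2}
\]
to $\dot{\mathcal M}$. What remains is $\sum_i\Re\br{q_ig_i,\ii[H,E_i]g_i}$. A direct computation gives
\begin{equation}\label{eq:flux}
\ii[H,E_i]=\sum_{j\ne i}p_j\cdot\{q_i-q_j,\varphi_{ij}'\}p_j+\{q_i,V_i[\varphi']\}+\sum_{j\ne i}\{p_j,\mathsf b_{ij}\},
\end{equation}
where $\mathsf b_{ij}=\nabla_jV_i[\varphi]-\varphi_{ij}\nabla_jV$. Explicitly,
\[
\mathsf b_{ij}=\frac12\sum_{l\ne i}\Bigl((\varphi_{il}-\varphi_{ij})\nabla W(x_j-x_l)-e\,\varphi'_{ij}W(x_j-x_l)\Bigr)-\varphi_{ij}\nabla W(x_j-x_i).
\]
Hence $|\mathsf b_{ij}|\lesssim\sn_j(\kappa_{ij}+1/L)$, and its derivatives are $O(\sn_j)$. We treat the three terms of \eqref{eq:flux} in turn.

\emph{Step 2: The first term.} We combine the pairs $(i,j)$ and $(j,i)$. As $\varphi'$ is even, they give $\br{\phi_{ij},\mathcal S\phi_{ij}}$, where
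\[
\mathcal S=\Re\bigl(q_i^{s-1}\{q_i-q_j,\varphi'_{ij}\}q_i^{s-2}-q_j^{s-1}\{q_i-q_j,\varphi'_{ij}\}q_j^{s-2}\bigr).
\]
This is a symmetric differential operator of order $2s-2$, with real coefficients and principal symbol $2\varphi_{ij}'\sigma_{ij}$. The same is true of $2\kappa_{ij}^{1/2}\sigma_{ij}\kappa_{ij}^{1/2}-2\bar\kappa\sigma_{ij}$. A symmetric operator with real coefficients has even order, so the difference has order at most $2s-4$. By \eqref{eq:b0},
\begin{equation}\label{eq:pair}
\sum_{i\ne j}\|\br{p_i}^{b-1}\phi_{ij}\|^2\lesssim\lambda P^{2b-2s}\cG\qquad(1\le b\le s).
\end{equation}
We use $b=s-1$ for the difference and $b=s$ for the term with $\bar\kappa$. Thus the first term contributes at least $2\mathcal I_e-C\cR$.

\emph{Step 3: The second term.} It contributes
\[
2\sum_i\int V_i[\varphi']|q_ig_i|^2-\frac{|e|^4}2\sum_i\int V_i[\varphi''']|g_i|^2\ge2\mathcal J_e-C\cR,
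\]
because $|V_i[f]|\lesssim\|f\|_\infty\cW$.

\emph{Step 4: The third term.} Write $\{p_j,\mathsf b_{ij}\}=2\mathsf b_{ij}\cdot p_j-\ii\operatorname{div}_j\mathsf b_{ij}$. In the divergence term we integrate by parts in $x_i$, which leaves $O(\sum_i\int\cW|g_i|^2)=O(\cR)$. The rest is at most
\[
C\sum_{i\ne j}\int\sn_j(\kappa_{ij}+1/L)\,|q_ig_i|\,|p_jg_i|.
\]
By \eqref{eq:ss}, the part with $1/L$ is
\[
\lesssim L^{-1}\sum_i\int\bigl(\cW|q_ig_i|^2+\cW^{1/2}|Dg_i|^2\bigr)\lesssim\lambda\cG/L.
\]
By \eqref{eq:ss} and Young's inequality, the other part is at most
\[
\mathcal J_e+C\cG+C\sum_{i\ne j}\int\kappa_{ij}\sn_j|q_i^{s-2}\phi_{ij}|^2.
\]
Split $q_i^{s-2}=q_j^{s-2}+(q_i^{s-2}-q_j^{s-2})$. Since $|q_j^{s-2}\phi_{ij}|=|p_ig_j|$, the first piece gives at most
\[
C\sum_j\|Dg_j\|\,\|\sn_jDg_j\|\lesssim\lambda P^{-2}(\cG\cD)^{1/2}.
\]
In the second piece we replace $\sn_j$ by $C\lambda^{1/2}$. We then commute $\kappa_{ij}^{1/2}$ through $q_i^{s-2}-q_j^{s-2}$. By \eqref{eq:pair} with $b=s-2$ this costs $\lambda^{3/2}P^{-4}\cG\le\cR$. Finally we use
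\[
(q_i^{s-2}-q_j^{s-2})^2\lesssim P^{-2}\sigma_{ij}+P^{2s-4},\qquad\sum_{i\ne j}\|\phi_{ij}\|^2\le\|K\psi\|^2\lesssim\lambda^2.
\]
The second piece is therefore $\lesssim\lambda^{1/2}P^{-2}\mathcal I_e+\cR\le\varepsilon\mathcal I_e+\cR$. For small $\varepsilon$, Steps 1--4 prove \eqref{eq:claim}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:cloud}]
Lemmas \ref{lem:energy} and \ref{lem:mor} and H\"older's inequality give
\[
\cG^*\le\cG(0)+C\bigl(TP^{-2}\Theta^{3/4}+TP^{-3}\Theta\bigr)\cG^*.
\]
The bracket is at most $\varepsilon+\varepsilon^{4/3}$. For small $\varepsilon$ we get $\cG^*\le2\cG(0)$.
\end{proof}

\section{Propagation of local moments}\label{sec:boot}

\subsection{Insertion and localization}

\begin{lemma}[Insertion]\label{lem:ins}
Let $f$ be smooth, $a^\#\in\{a,a^*\}$ and $\psi'=(1+\cN)^{1/2}\psi$. Then
\[
\|\hat H^ka^\#(f)\psi\|\lesssim\|\hat H^k\psi'\|,\qquad G_s(a^\#(f)\psi)\lesssim G_s(\psi')+\|\psi'\|^2.
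\]
\end{lemma}

\begin{proof}
On the $N$-particle sector, $a^*(f)\psi$ is $\sqrt{N+1}$ times the (anti)symmetrization of $f\otimes\psi$. This projection commutes with $\hat H$ and $\dG(|p|^{2s})$. Similarly, $a(f)\psi$ is $\sqrt N$ times a partial inner product with $f$. Adding one particle increases $\cW$, and by at most a constant factor. Now apply Lemma \ref{lem:ell}.
\end{proof}

We use Fock space localization \cite{DG} to remove the particles outside a nonempty set $Y\subset\Lambda$. Choose a smooth $\eta$ with $\one_Y\le\eta\le\one_{Y[1]}$ and uniformly bounded derivatives. The isometry $u\mapsto(\eta u,\sqrt{1-\eta^2}\,u)$ induces an isometry $\Gamma_Y:\cF\to\cF\otimes\cF$. We put $\psi^Y=\Gamma_Y\psi$ and regard the second copy of $\cF$ as part of the passive space. The isometry intertwines all operators that act only on particles in $Y$. In particular,
\begin{equation}\label{eq:same}
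\|O\psi^Y\|=\|O\psi\|\qquad(O\in\fA_Y).
\end{equation}
Let $\cE$ be at least the number of sites in $Y[2]$.

\begin{lemma}[Localization]\label{lem:loc}
$\|\psi^Y\|_{(k)}\lesssim m_{4k}(\psi)$ and $G_s(\psi^Y)\lesssim\cE\,m_s(\psi)^2$.
\end{lemma}

\begin{proof}
We have $G_s(\psi^Y)=\br{\psi,\dG(\eta|p|^{2s}\eta)\psi}$, which gives the second bound. The particle positions in $\psi^Y$ arise from those in $\psi$ by keeping each particle with probability $\eta^2$. Moreover, $\cW\lesssim\sum_{z\in Y[2]}(1+n_z)^2$ on these configurations. By Jensen's inequality, in $\psi^Y$,
\[
\br{\cW^{2k}}\lesssim\cE^{2k}m_{4k}(\psi)^2,\qquad\br{\cN^j}\lesssim\cE^jm_j(\psi)^2.
\]
By Jensen's and Young's inequalities,
\[
K^{2k}\le\cN^{2k-1}\dG(|p|^{4k})\le\cE^{2k-1}\bigl(\cN(\cN/\cE)^{4k-2}+\dG(|p|^{8k})\bigr).
\]
So $\br{K^{2k}}\lesssim\cE^{2k}m_{4k}(\psi)^2$ as well. Apply Lemma \ref{lem:ell}.
\end{proof}

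\begin{lemma}\label{lem:cloudmom}
For odd $s\ge3$ there is $s'$ such that $m^A_{s,T}(\psi^Y)\lesssim\lambda^cP^sm_{s'}(\psi)$ for all admissible $P$.
\end{lemma}

\begin{proof}
For large $k$ put $\mathsf N_k(\Psi)=P^{-s}G_s(\Psi)^{1/2}+\|\Psi\|_{(k)}$. Lemma \ref{lem:loc}, Proposition \ref{prop:cloud} and Lemma \ref{lem:ins} give, in this order,
\[
\mathsf N_k(\psi^Y)\lesssim\lambda\,m_{s'}(\psi),\qquad\mathsf N_k(\Psi_t)\lesssim\lambda\,\mathsf N_k(\Psi),\qquad\mathsf N_k(a^\#(f)\Psi)\lesssim\lambda\,\mathsf N_{k+1}(\Psi).
\]
In the last bound, the sectors $N>\lambda$ are again controlled by $\|\cdot\|_{(k)}$. Always $1+n_z\le\cW$, and $1+n_z\lesssim\cW^{1/2}$ if $W(0)>0$. So in both cases of admissibility, $m_s(\Psi)\lesssim\lambda P^s\mathsf N_k(\Psi)$. Combine these four bounds.
\end{proof}

\subsection{Proof of Proposition \ref{prop:mom}}
Let $Q_0=C_0T^\alpha$, with $C_0$ chosen last. We take $\delta$ small, then $s$ large, and then $s_1\ge s$ large and odd. For $Q\in\{Q_0,2Q_0,4Q_0,\dots\}$ set
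\[
v=Q^{1+\delta},\qquad R=CTv^{1+\delta},\qquad\cE=C\min(R,L)^d,\qquad P=Q^{1-\delta}.
\]

\emph{Step 1: $P$ is admissible at order $s_1$.} Let $\mathsf r=1+1/\alpha$, so that $T\le Q^{\mathsf r-1}$. Up to factors $Q^{O(\delta)}$,
\[
\lambda\lesssim Q^{d\mathsf r},\qquad\Theta\lesssim Q^{2d\mathsf r-4}+Q^{(d-1)\mathsf r}.
\]
So the left side of \eqref{eq:adm} is bounded by a negative power of $Q$ if $\delta$ is small and
\[
d\mathsf r<4,\qquad\mathsf r-3+\tfrac34(d-1)\mathsf r<0,\qquad\mathsf r-3+\tfrac34(2d\mathsf r-4)<0.
\]
These say that $\mathsf r$ is less than $\frac{12}{3d}$, $\frac{12}{3d+1}$ and $\frac{12}{3d+2}$. The last condition is the strongest, and it is equivalent to $\alpha>\gamma_d-1$. If instead $d=1$ and $\alpha>1$, then $\mathsf r<2$ and $P\ge\lambda^{1/2}$. In both cases $P$ is admissible for large $C_0$.

\emph{Step 2: A local detector.} Define $O=O_{z,Q}\in\fA_{B_1(z)}$, with $0\le O\le1$, by
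\[
O^2=Q^{-2}\dG\bigl(\chi_z\one(|p|>Q)\chi_z\bigr)\one(n_z\le Q^2)+\one(n_z>Q^2).
\]
Markov's inequality and a dyadic decomposition of $\br p^{2s}$ and $(1+n_z)^{s+1}$ give
\begin{gather}
\|O_{z,Q}\Psi\|\le Q^{-s_1}m_{s_1}(\Psi),\label{eq:markov}\\
m_s(\Psi)\lesssim Q_0^{s+1}\|\Psi\|+\max_z\sum_QQ^{s+1}\|O_{z,Q}\Psi\|.\label{eq:dyadic}
\end{gather}

\emph{Step 3: Comparison with a finite cloud.} Let $\Psi=e^{-\ii t_2H}A'e^{-\ii t_1H}\psi$ be as in the definition of $m^A_{s,T}$. We apply \eqref{eq:strong} with $X=B_1(z)$, then \eqref{eq:trunc}, and then \eqref{eq:strong} with $X=B_{R+1}(z)\cup B_1(x)$. The operator $O'=\tilde\tau_{t_1}(\tilde\tau_{t_2}(O)A'^{\le})$ thus satisfies
\begin{equation}\label{eq:cmp}
\bigl|\|O\Psi\|-\|O'\psi\|\bigr|\lesssim Q^cv^{-s}m^A_{s,T}(\psi).
\end{equation}
It lies in $\fA_Y$ for $Y=B_{2R+1}(z)\cup B_{R+1}(x)$, and $Y[2]$ contains at most $\cE$ sites.

The operator $O'$ does not depend on the vector, and \eqref{eq:cmp} also holds at order $s_1$. So we may apply it at that order to $\psi^Y$. Combining the two instances with \eqref{eq:same}, \eqref{eq:markov} and Lemma \ref{lem:cloudmom}, we find
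\begin{align*}
\|O_{z,Q}\Psi\|&\lesssim Q^{c-s_1}m^A_{s_1,T}(\psi^Y)+Q^cv^{-s}m^A_{s,T}(\psi)\\
&\lesssim Q^{c-\delta s_1}m_{s'}(\psi)+Q^{c-(1+\delta)s}m^A_{s,T}(\psi).
\end{align*}

\emph{Step 4: Absorption.} By \eqref{eq:trunc} with $v=Q_0^{1+\delta}$,
\[
\|\Psi\|\lesssim Q_0^c\|\psi\|+Q_0^{c-(1+\delta)s}m^A_{s,T}(\psi).
\]
Since $c$ does not depend on $s$ or $s_1$, we can choose $\delta s\ge c+2$ and $\delta s_1\ge c+s+2$. Then \eqref{eq:dyadic} yields
\[
m^A_{s,T}(\psi)\le CQ_0^{s+c}m_{s'}(\psi)+CQ_0^{-1}m^A_{s,T}(\psi),
\]
with $C$ independent of $C_0$. The left side is finite because $\psi\in\mathscr D$. For large $C_0$ the last term is absorbed. \qed

\section{Moments near equilibrium}\label{sec:gibbs}

In this section $W(0)>0$, $H_\mu=H-\mu\cN$, and $\rho$ is the Gibbs state. Constants may depend on $\mu$ and $\beta_0$. Vectors are Hilbert--Schmidt operators on $\cF$, and $\cL\Psi=H_\mu\Psi-\Psi H_\mu$ is the Liouvillian. We write $\br O_\Psi=\br{\Psi,O\Psi}$.

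Let $\mathscr S\subset\mathscr D$ consist of those $\Psi$ for which all $\hat H^k\Psi\hat H^k$ are Hilbert--Schmidt. At fixed $L$ we have $V\ge c_L\cN^2-C\cN$. Hence $\rho^{1/2}\in\mathscr S$. More generally, $X\rho^{1/2}\in\mathscr S$ if $X$ is bounded and this vector has bounded $\cL$-spectrum. All quantities below are therefore finite.

\subsection{Vectors with bounded excitation energy}

\begin{lemma}\label{lem:band}
Let $\omega\ge1$, and let $\Psi=X\rho^{1/2}$ have $\cL$-spectrum in $[-\omega,\omega]$, with $X$ bounded. For every $s$ there is $\ell_s$ such that
\[
\sup_tm_s(e^{-\ii t\cL}\Psi)\lesssim\omega^{\ell_s}\bigl(\|\Psi\|+e^{-\omega/2}\|X\|\bigr).
\]
\end{lemma}

\begin{proof}
All vectors $\Psi(t)=e^{-\ii t\cL}\Psi$ satisfy the hypothesis with the same $\|X\|$. Put
\[
N_j=\sup_{t,z}\br{(1+n_z)^j}_{\Psi(t)},\qquad a_s=\sup_{t,z}\br{\cA_{s,z}}_{\Psi(t)}.
\]
We have $\cL\Psi=\int g(t)\Psi(t)\,\mathrm dt$ for a function with $\|g\|_1\lesssim\omega$. So the corresponding suprema for $\cL\Psi$ are $\lesssim\omega^2N_j$ and $\lesssim\omega^2a_s$.

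\emph{Step 1: Energy--entropy balance.} If $\Phi'=X'\rho^{1/2}$, then $e^{-\beta\cL/2}\Phi'=\rho^{1/2}X'$. The inequality $y\le\vartheta+e^{y-\vartheta}$ gives
\begin{equation}\label{eq:eeb}
-\beta\br{\Phi',\cL\Phi'}\le\vartheta\|\Phi'\|^2+e^{-\vartheta}\|\rho^{1/2}X'\|_2^2.
\end{equation}
Let $e_k$, $k\in\frac\pi2\mathbb Z^d$, be the normalized plane waves on the cube $B_2(z)$, and $Y_k=a(\chi_ze_k)$. Then
\[
\sum_k\br k^{2s}Y_k^*Y_k=\cA_{s,z},\qquad\sum_k\br k^{2s}Y_k^*[Y_k,H_\mu]=\sum_i(\chi_z\br p^{2s}\chi_z)_i(p_i^2+U_i-\mu)=:\mathcal B_s.
\]
Let $\varrho=\cA_{0,z}=\dG(\chi_z^2)$, $F=(1+\varrho)^m$ with $m\in\mathbb N_0$, and $\Phi=F\Psi$. We apply \eqref{eq:eeb} with $X'=Y_kFX$ and $\vartheta=\omega+|k|$, multiply by $\br k^{2s}$ and sum over $k$. Since $\|\rho^{1/2}Y_kF\|_2^2\lesssim\Tr\rho(1+n_z)^{2m+1}$, we obtain
\begin{equation}\label{eq:bal}
\Re\br{\mathcal B_s}_\Phi\le\Re\br{\Phi,\cA_{s,z}\cL\Phi}+\tfrac12\br{\cA_{s+1,z}}_\Phi+C\omega\br{\cA_{s,z}}_\Phi+Ce^{-\omega}\|X\|^2\Tr\rho(1+n_z)^{2m+1}.
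\end{equation}
The same holds for every $\Psi(t)$.

\emph{Step 2: Particle number.} Take $s=0$. We have $\Re\chi_z^2p^2=\chi_zp^2\chi_z-|\nabla\chi_z|^2$. Tiling by small cubes gives $\sum_i\chi_z^2(x_i)U_i\ge c_0\varrho^2-C\varrho$ with $c_0>0$. Hence
\[
\Re\mathcal B_0\ge\cA_{1,z}+c_0\varrho^2-Cn_z.
\]
Next, $\cL\Phi=F\cL\Psi+[K,F]\Psi$. The first part contributes $O(\omega N_{2m+1})$ to \eqref{eq:bal}. The second contributes
\[
\Re\br{\varrho F[K,F]}_\Psi=\br{DF\cdot D(\varrho F)}_\Psi\lesssim N_{2m},
\]
because $|D\varrho|^2\lesssim\varrho$. Since $n_z$ is bounded by a sum of boundedly many $\cA_{0,z'}$, we arrive at
\[
N_{2m+2}\lesssim\omega N_{2m+1}+e^{-\omega}\|X\|^2\max_z\Tr\rho(1+n_z)^{2m+1}.
\]
For $X=1$ and $\omega=1$, this and H\"older's inequality show that all number moments of $\rho$ are $O(1)$. For general $X$, Young's inequality then gives
\[
N_{2m+2}\lesssim\omega^{2m+2}\|\Psi\|^2+e^{-\omega}\|X\|^2.
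\]

\emph{Step 3: Momentum.} Take $m=0$. The kinetic part of $\Re\br{\mathcal B_s}_\Psi$ is at least $\br{\cA_{s+1,z}}_\Psi-C(a_sa_{s+1})^{1/2}$, because $\chi_zp^2-\br p^2\chi_z$ has order one. Let $k_i$ be one plus the number of particles other than $i$ in $B_{r_0+1}(z)$. On $\supp\chi_z$, the function $U_i-\mu$ multiplies $H^s$ in $x_i$ with norm $O(k_i)$. So the remaining part is bounded in modulus by
\[
C\sum_i\|k_i^{1/2}\br{p_i}^s\chi_z(x_i)\Psi\|^2\le\epsilon a_{s+1}+C_\epsilon N_{s+2}.
\]
Now \eqref{eq:bal} gives $a_{s+1}\lesssim\omega a_s+N_{s+2}+e^{-\omega}\|X\|^2$. Since $\omega a_s\le\epsilon a_{s+1}+C_\epsilon\omega^{s+1}N_1$, Step 2 completes the proof.
\end{proof}

\subsection{Proof of Proposition \ref{prop:gibbs}}
Call $\Psi\in\mathscr S$ \emph{tame} if the following hold for all $j$, with constants that are uniform in $L$, $\beta$ and any time parameters:
\begin{itemize}
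\item[(T1)] $\|\cL^j\Psi\|\le C_j$;
\item[(T2)] for each $\omega\ge1$ there is a bounded $X_\omega$ with $\|X_\omega\|\lesssim\omega^c$ and $\|\Psi-X_\omega\rho^{1/2}\|\le C_j\omega^{-j}$.
\end{itemize}
The vector $\rho^{1/2}$ is tame, and $e^{-\ii t\cL}$ preserves tameness.

\emph{Step 1: Tame vectors have bounded moments.} Put $\Psi^\omega=\theta(|\cL|/\omega)X_\omega\rho^{1/2}$, with $\theta$ as in Section \ref{sec:approx}. Then $\|\Psi-\Psi^\omega\|$ decays faster than any power of $\omega$. Writing the multiplier as a time average shows that $\cL^j\Psi^\omega=X'\rho^{1/2}$ with $\|X'\|\lesssim\omega^{j+c}$. We apply Lemma \ref{lem:band} to $\cL^j\Psi^1$ and to $\cL^j(\Psi^{2\omega}-\Psi^\omega)$, and sum over dyadic $\omega$. This gives
\begin{equation}\label{eq:tame}
m_s(\cL^j\Psi)\lesssim1\qquad\text{for all }s,j.
\end{equation}

\emph{Step 2: Polynomials preserve tameness.} Let $A\in\mathfrak P(x)$. For (T2) take $A^\le X_\omega$ with $v=\omega$, and use \eqref{eq:trunc} and \eqref{eq:tame}. For (T1) expand
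\[
\cL^j(A\Psi)=\sum_{l=0}^j\binom jl\ad_{H_\mu}^l(A)\,\cL^{j-l}\Psi.
\]
The operator $\ad_{H_\mu}^l(A)$ involves only $A$, $\cN_{B_1(x)}$ and the $h_z$ near $x$. So it is intertwined by $\Gamma_Y$ for a ball $Y$ of bounded radius. Lemmas \ref{lem:ins} and \ref{lem:loc} with $\cE=O(1)$ give, for some $k$,
\[
\|\ad_{H_\mu}^l(A)\Phi\|=\|\ad_{H_\mu}^l(A)\Phi^Y\|\lesssim\|\hat H^k\Phi^Y\|\lesssim m_{4k}(\Phi).
\]
Now (T1) follows from \eqref{eq:tame}.

\emph{Step 3: Conclusion.} We have $e^{-\ii tH}\Psi=e^{-\ii t\mu\cN}(e^{-\ii t\cL}\Psi)e^{-\ii tH_\mu}$. The two outer factors do not affect $m_s$. Commuting $e^{-\ii t\mu\cN}$ through $A$ only multiplies the test functions by phases. So every vector in the definitions of $m^A_{s,T}(\rho^{1/2})$ and $m^A_{s,T}(B\rho^{1/2})$ has the moments of a tame vector, and \eqref{eq:tame} applies. \qed

\appendix
\section{Equivalence of energy norms}\label{app}

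\begin{proof}[Proof of Lemma \ref{lem:ell}]
The cases $k=0,1$ and $N=0$ are clear. For $b\ge1$, the tensor $D^bV$ has $O(N)$ entries of size $O(N)$, and its other $O(N^2)$ nonzero entries have size $O(1)$. Thus
\[
|D^b\cW|\lesssim N^{3/2}\le N^{1/2}\cW.
\]
Also $N^{1/2}[u]_{k-1}\le[u]_k$ and $N^{1/2}\|\hat H^{(k-1)/2}u\|\le\|\hat H^{k/2}u\|$. Any fixed power $\omega$ of $\cW$ satisfies $|D\omega|\lesssim N^{1/2}\omega$. Two integrations by parts and the Leibniz rule give, respectively,
\begin{equation}\label{eq:A}
\|\omega\Delta g\|\lesssim\|\omega D^2g\|+N^{1/2}\|\omega Dg\|,\qquad\|\cW^{(k-b)/2}[D^b,\cW]u\|\lesssim N[u]_k.
\end{equation}
Hence $[\hat Hu]_k\lesssim[u]_{k+2}$, and by induction $\|\hat H^{k/2}u\|\lesssim[u]_k$.

For the converse let $k\ge1$, $0\le b\le k$, $\omega=\cW^{(k-b)/2}$ and $g=D^bu$. Integrating by parts in $\br{\omega^2g,\hat Hg}$ and using \eqref{eq:A}, we get
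\[
\|\omega Dg\|^2+\|\omega\cW^{1/2}g\|^2\lesssim|\br{\omega^2D^bu,D^b\hat Hu}|+N[u]_k^2.
\]
The inner product is at most $[u]_{k+1}[\hat Hu]_{k-1}$. For $b<k$, move a factor $\cW^{1/2}$ to the left; for $b=k$, use Plancherel's theorem. So $[u]_{k+1}\lesssim[\hat Hu]_{k-1}+N^{1/2}[u]_k$, and by induction $[u]_k\lesssim\|\hat H^{k/2}u\|$.

Finally let $x_b=\|\cW^{(k-b)/2}D^bu\|$. One integration by parts and \eqref{eq:A} give $x_b^2\lesssim x_{b-1}(x_b+x_{b+1})$ for $0<b<k$. By induction on $b$, we have $x_b\le C_\epsilon x_0+\epsilon x_{b+1}$ for every $\epsilon>0$. Therefore $[u]_k\lesssim x_0+x_k=\|\cW^{k/2}u\|+\|K^{k/2}u\|$.
\end{proof}

\begin{thebibliography}{CKSTT}\footnotesize
\bibitem[BR]{BR} O. Bratteli, D. W. Robinson, \emph{Operator Algebras and Quantum Statistical Mechanics 2}, 2nd ed., Springer, 1997.
\bibitem[CMP]{CMP} E. Caglioti, C. Marchioro, M. Pulvirenti, Non-equilibrium dynamics of three-dimensional infinite particle systems, Commun. Math. Phys. 215 (2000).
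\bibitem[CLY]{CLY} C.-F. Chen, A. Lucas, C. Yin, Speed limits and locality in many-body quantum dynamics, Rep. Prog. Phys. 86 (2023).
\bibitem[CKSTT]{CKSTT} J. Colliander, M. Keel, G. Staffilani, H. Takaoka, T. Tao, Global existence and scattering for rough solutions of a nonlinear Schr\"odinger equation on $\mathbb R^3$, Comm. Pure Appl. Math. 57 (2004).
\bibitem[DG]{DG} J. Derezi\'nski, C. G\'erard, Asymptotic completeness in quantum field theory. Massive Pauli--Fierz Hamiltonians, Rev. Math. Phys. 11 (1999).
\bibitem[EL]{EL} A. Elgart, M. Lemm, Lieb--Robinson bounds for Bose--Hubbard Hamiltonians via path expansions, arXiv:2611.02263.
\bibitem[FD]{FD} J. Fritz, R. L. Dobrushin, Non-equilibrium dynamics of two-dimensional infinite particle systems with a singular interaction, Commun. Math. Phys. 57 (1977).
\bibitem[GNRS]{GNRS} M. Gebert, B. Nachtergaele, J. Reschke, R. Sims, Lieb--Robinson bounds and strongly continuous dynamics for a class of many-body fermion systems in $\mathbb R^d$, Ann. Henri Poincar\'e 21 (2020).
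\bibitem[HHKL]{HHKL} J. Haah, M. B. Hastings, R. Kothari, G. H. Low, Quantum algorithm for simulating real time evolution of lattice Hamiltonians, arXiv:1801.03922.
\bibitem[HLS]{HLS} B. Hinrichs, M. Lemm, O. Siebert, On Lieb--Robinson bounds for a class of continuum fermions, Ann. Henri Poincar\'e 26 (2025).
\bibitem[KS]{KS} T. Kuwahara, K. Saito, Lieb--Robinson bound and almost-linear light cone in interacting boson systems, Phys. Rev. Lett. 127 (2021).
\bibitem[KVS]{KVS} T. Kuwahara, T. V. Vu, K. Saito, Effective light cone and digital quantum simulation of interacting bosons, Nat. Commun. 15 (2024).
\bibitem[La]{La} O. E. Lanford III, The classical mechanics of one-dimensional systems of infinitely many particles I, Commun. Math. Phys. 9 (1968).
\bibitem[LLS]{LLS} M. Lemm, H. Lu, H. P. Singh, Lieb--Robinson bound for one-dimensional continuum fermions, arXiv:2611.11655.
\bibitem[LS]{LS} M. Lemm, O. Siebert, On the lattice $\phi^4$ model: Lieb--Robinson bounds and digital quantum simulation, arXiv:2611.41799.
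\bibitem[LR]{LR} E. H. Lieb, D. W. Robinson, The finite group velocity of quantum spin systems, Commun. Math. Phys. 28 (1972).
\bibitem[PTV]{PTV} F. Planchon, N. Tzvetkov, N. Visciglia, On the growth of Sobolev norms for NLS on 2- and 3-dimensional manifolds, Anal. PDE 10 (2017).
\bibitem[PV]{PV} F. Planchon, L. Vega, Bilinear virial identities and applications, Ann. Sci. \'Ec. Norm. Sup\'er. 42 (2009).
\bibitem[PHKM]{PHKM} I. Pr\'emont-Schwarz, A. Hamma, I. Klich, F. Markopoulou-Kalamara, Lieb--Robinson bounds for commutator-bounded operators, arXiv:0912.4544.
\bibitem[SKK]{SKK} C. Shang, D. Kim, T. Kuwahara, Polynomial and almost-linear light cones in lattice $\phi^4$ systems, arXiv:2612.09592.
\bibitem[Si]{Si} O. Siebert, Discontinuity of continuum fermion dynamics, arXiv:2609.34402.
\bibitem[YL]{YL} C. Yin, A. Lucas, Finite speed of quantum information in models of interacting bosons at finite density, Phys. Rev. X 12 (2022).
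\end{thebibliography}
\end{document}
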